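# Finite-time blow-up without finite variance for the partially confined NLS, and for the free NLS with $1/2<s_c<1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the focusing intercritical NLS on $\mathbb R^d\times\mathbb R$ with harmonic confinement in one direction, solutions below the ground state are known to scatter, blow up in finite time, or grow up in infinite time. We exclude the third possibility for all $d\ge1$ and all intercritical powers, with no symmetry or variance assumption. The same proof gives the Holmer–Roudenko strong conjecture for the free NLS in the range $1/2<s_c<1$, which the recent work of Yang and of Liu and Yang does not reach. We also obtain an a priori bound for solutions of arbitrary energy. The main tool is a virial weight built from the mass density, one scale at a time.

## 1. Introduction

### 1.1. Setting

Let $d\ge1$, $n=d+1$, and
$$\frac4d<\alpha<\frac4{d-1}\qquad(4<\alpha<\infty\ \text{ if }d=1).\tag{1.1}$$
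Equivalently, $s_c=\frac n2-\frac2\alpha$ lies in $(\frac12,1)$. We study
$$i\partial_tu+\Delta u-Vu=-|u|^\alpha u,\qquad z\in\mathbb R^n,\tag{1.2}$$
in two cases. In both, $x\in\mathbb R^{d_x}$ denotes the unconfined variables.

* **Confined case:** $z=(x,y)\in\mathbb R^d\times\mathbb R$, $V=y^2$, $d_x=d$.
* **Free case:** $z=x$, $V=0$, $d_x=n$.

On $\Sigma=\{u\in H^1:V|u|^2\in L^1\}$ define
$$M=\|u\|_2^2,\qquad P=\|u\|_{\alpha+2}^{\alpha+2},\qquad G=\|u\|_\Sigma^2=\|\nabla u\|_2^2+\int V|u|^2+M,$$
$$E=\frac{G-M}2-\frac P{\alpha+2},\qquad Q=\|\nabla_xu\|_2^2-\frac{d_x\alpha}{2(\alpha+2)}P .$$
Each $u_0\in\Sigma$ generates a maximal solution $u\in C((-T_-,T_+);\Sigma)$. It conserves $M$ and $E$, and $\nabla u\in L^2_{t,\rm loc}L_z^{\alpha+2}$. At a finite endpoint, $\|\nabla u(t)\|_2\to\infty$. See [C, AC].

In the confined case put $S_\omega=E+\frac\omega2M$. Let $m_{GS}$ be the infimum of $S_\omega$ over the nonzero solutions $\phi\in\Sigma$ of
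$$-\Delta\phi+y^2\phi+\omega\phi=|\phi|^\alpha\phi.\tag{1.3}$$
Inside $\Sigma\setminus\{0\}$, set
$$\mathcal K^+_\omega=\{S_\omega<m_{GS},\ Q\ge0\},\qquad \mathcal K^-_\omega=\{S_\omega<m_{GS},\ Q<0\}.$$

### 1.2. Best previous results

For the confined equation, the following theorem is due to Ardila and Carles [AC] for $d\le4$, and to Liu, Ma, Song and Zheng [LMSZ] for $d\ge3$. We quote it in the form given in [LMSZ].

**Theorem A.** *Let $\omega>0$. If $u_0\in\mathcal K_\omega^+$, then $u$ is global and scatters in $\Sigma$. If $u_0\in\mathcal K_\omega^-$, then in each time direction either $u$ blows up in finite time, or $u$ is global and $\|\nabla u(t_k)\|_2\to\infty$ along a sequence of times. If in addition $|z|u_0\in L^2$, the blow-up is in finite time.*

For the free equation, finite-time blow-up is classical for data of finite variance [G], and for radial data when $\alpha\le4$ [OT]. For general data, the alternative "blow-up or grow-up" was proved in [HR, AN, DWZ]. Holmer and Roudenko [HR] conjectured, for the 3D cubic equation, that grow-up never occurs below the ground state. This is their *strong conjecture*.

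Yang [Y] recently proved that conjecture, and Liu and Yang [LY] extended the result to $n\ge2$ and $0<s_c\le\frac12$. Their method rests on a Gagliardo–Nirenberg estimate on hyperplanes. That estimate is false for $s_c>\frac12$ [LY, Remark 3.3], so it fails for every exponent in (1.1).

### 1.3. New results

We assume (1.1) throughout.

**Theorem 1 (confined case).** *Let $d\ge1$, $\omega>-1$ and $u_0\in\mathcal K_\omega^-$. Then $u$ blows up in finite time in both directions, and*
$$T_-+T_+\le C\big(d,\alpha,\omega,M(u_0),E(u_0)\big).$$

With the scattering half of Theorem A, this gives a true dichotomy. For $\omega>0$, a solution with $S_\omega<m_{GS}$ scatters if $Q(u_0)\ge0$ and blows up in finite time if $Q(u_0)<0$. We do not reprove the scattering half, and our proofs do not use Theorem A.

**Theorem 2 (free case).** *Let $n\ge2$, $\frac12<s_c<1$ and $g=(1-s_c)/s_c$. Let $\Phi$ be the ground state of $-\Delta\Phi+\Phi=\Phi^{\alpha+1}$. Suppose $u_0\in H^1(\mathbb R^n)$ satisfies*
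$$M(u_0)^gE(u_0)<M(\Phi)^gE(\Phi),\qquad M(u_0)^g\|\nabla u_0\|_2^2>M(\Phi)^g\|\nabla\Phi\|_2^2 .$$
*Then $T_-+T_+\le C(n,\alpha,M(u_0),E(u_0))$.*

Together with [Y, LY], this proves the strong conjecture for all $n\ge2$ and $0<s_c<1$. Both theorems follow from a result with no restriction on the energy.

**Theorem 3.** *In either case, let $u$ be a solution of mass $M>0$ and energy $E$.*

*(a) If $Q(u(t))\le-q_0<0$ on an interval $J$, then $|J|\le C(d,\alpha,M,E,q_0)$.*

*(b) If $[t_0-2h,t_0+2h]\subset(-T_-,T_+)$, then*
$$\int_{t_0-h}^{t_0+h}\|u(t)\|_\Sigma^2\,dt\le C(d,\alpha,M,E)\,(h+h^{-1}).$$

By (b), every forward global solution satisfies $\sup_{t\ge0}\int_t^{t+1}\|u\|_\Sigma^2<\infty$. Taking $h=(T_+-t_0)/3$ shows that every solution with $T_+<\infty$ satisfies $\liminf_{t\uparrow T_+}(T_+-t)\|u(t)\|_\Sigma<\infty$.

### 1.4. Method

Put $s=2s_c=n-4/\alpha\in(1,2)$. The nonlinearity matters only at centres of balls of some radius $r$ that carry mass $\gtrsim r^s$. Since $s>1$, such points can fill an arbitrarily long thin filament. A weight $a$ with uniformly bounded gradient therefore cannot have $D^2a\approx I$ at all of them.

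We construct a weight with $0\le D^2a\le I$, up to a small error, such that *all but one* of the eigenvalues of $D^2a$ are close to $1$ at these points. This is possible because $s<2$. It suffices when $\|u\|_\Sigma$ is large, because $\alpha>4/(n-1)$. When $\|u\|_\Sigma$ is bounded, the same construction at large scales in $x$ recovers the sharp functional $Q$.

From Yang [Y] we take the idea of a bounded, mass-adapted multiplier whose time derivative has a favourable sign, and the closing Riccati argument. Our building blocks are localized interaction Morawetz weights, in the spirit of [CKSTT]. Virial arguments that treat the directions unequally appear in [Mar]. The new ingredient is the multiscale construction in Sections 3 and 4.

## 2. Preliminaries

Let $\rho=|u|^2$ and $j=2\operatorname{Im}(\bar u\nabla u)$. Mollifying (1.2) gives the usual local conservation laws in distributions:
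$$\partial_t\rho+\operatorname{div}j=0,\qquad \partial_tj=-4\operatorname{div}\operatorname{Re}(\nabla\bar u\otimes\nabla u)+\nabla\Delta\rho+\tfrac{2\alpha}{\alpha+2}\nabla|u|^{\alpha+2}-2\rho\nabla V .$$

Let $J$ be a compact interval. Call a function $f$ on $J\times\mathbb R^n$ *regular* if $\nabla^if$ and $\partial_t\nabla^if$ are bounded and continuous for all $i\ge0$. If $a$ is real and regular, testing with cut-off mollifications of $\nabla a$ shows that $Y=\int\nabla a\cdot j$ is $C^1$, with
$$Y'=4\int D^2a(\nabla u,\nabla\bar u)-\frac{2\alpha}{\alpha+2}\int\Delta a\,|u|^{\alpha+2}+\int\partial_t\nabla a\cdot j+\int\nabla\Delta a\cdot\nabla\rho-2\int\rho\,\nabla a\cdot\nabla V.\tag{2.1}$$

For a density $\rho\ge0$ write $\mu(z,r)=\int_{B(z,r)}\rho$. For $f\in L^1$, let $f^*(z)\in[0,\infty]$ be the least constant such that
$$\int_{B(z,r)}|f|\le f^*(z)\,\mu(z,r)\quad\text{for all }r>0 .$$
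The centred maximal operator of any Radon measure is bounded on $L^2$ of that measure, with a constant depending only on the dimension [Mat, Theorem 2.19]. Hence, if $f=0$ a.e. on $\{\rho=0\}$,
$$\int(f^*)^2\rho\le C\int_{\{\rho>0\}}\frac{|f|^2}{\rho}.\tag{2.2}$$
For $f=j$ and $f=\nabla\rho$, the right side is at most $C\|\nabla u\|_2^2$.

**Lemma 4.** *Let $u\in H^1(\mathbb R^n)$, $\varepsilon>0$ and $0<r_*\le1$. Suppose $\mu(z,r)\le\varepsilon r^s$ for all $z$ in a measurable set $\mathcal U$ and all $r\in[r_*,1]$. Then*
$$\int_{\mathcal U}|u|^{\alpha+2}\le C\varepsilon^{\alpha/2}\|u\|_{H^1}^2+\int_{\{|u|>\varepsilon^{1/2}r_*^{-2/\alpha}\}}|u|^{\alpha+2}.$$
*As $r_*\to0$, the last term tends to $0$ uniformly on bounded subsets of $H^1$.*

*Proof.* We use Hedberg's argument [H]. Let $\mathcal M$ be the Hardy–Littlewood maximal operator. There is $C_0\ge1$ such that, for a.e. $z$ and all $r>0$,
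$$|u(z)|\le C_0\,r\,\mathcal M|\nabla u|(z)+C_0\big(r^{-n}\mu(z,r)\big)^{1/2}.$$
For $z\in\mathcal U$ with $u(z)\ne0$, define $r$ by $|u(z)|=2C_0\varepsilon^{1/2}r^{-2/\alpha}$.

If $r<r_*$, then $z$ belongs to the domain of the last integral. If $r>1$, then $|u(z)|^\alpha\le C\varepsilon^{\alpha/2}$. Otherwise the second term above is at most $|u(z)|/2$, because $(n-s)/2=2/\alpha$. In that case
$$|u|^{\alpha+2}\le C|u|^\alpha r^2(\mathcal M|\nabla u|)^2\le C\varepsilon^{\alpha/2}(\mathcal M|\nabla u|)^2 .$$
Integration gives the inequality. The final claim holds because $H^1\subset L^p$ for some $p>\alpha+2$. ∎

## 3. A matrix recursion

In Sections 3 and 4 the dimension $n\ge1$ is arbitrary, and $k\in\{1,2\}$ with $k\le n$. Matrices are real and symmetric, and $|\cdot|$ is the operator norm. For $0<H<I$ let
$$\pi_k(H)=\text{the product of the $k$ largest eigenvalues of }H^{-1}-I .$$
If $\pi_k(H)\le\varepsilon^k$, then at most $k-1$ eigenvalues of $H$ are smaller than $1-\varepsilon$.

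**Lemma 5.** *Let $0<b<1$ and $0<\delta<\frac14$. There are $T\ge1$, $\varepsilon_0>0$ and a compact set $\mathcal H\subset\{0<H<I\}$ with the following property. Let $t_l,\Omega_l,\mathcal E_l$, $0\le l<N$, satisfy*
$$0\le t_l\le\varepsilon_0,\qquad\sum t_l\le T+3,\qquad\Omega_l\ge0,\qquad\operatorname{tr}\Omega_l\le k-b,\qquad\sum|\mathcal E_l|\le\varepsilon_0 .$$
*Let $H_0,\dots,H_N$ be matrices with $\delta I\le H_0\le(1-\delta)I$ such that, whenever $l<N$ and $H_l\in\mathcal H$,*
$$H_{l+1}=H_l+t_lA_l^{1/2}(I-\Omega_l)A_l^{1/2}+\mathcal E_l,\qquad A_l=H_l(I-H_l).$$
*Then every $H_l$ lies in $\mathcal H$, and $\pi_k(H_N)\le3\pi_k(H_0)$. If $\sum t_l\ge T$, then $\pi_k(H_N)\le\delta$.*

*Proof.* Choose $T\ge1$ with $3\delta^{-k}e^{-bT}\le\delta$. Write $Z=H^{-1}-I$ and set
$$\mathcal H=\{0<H<I:\ |Z|,\,|Z^{-1}|\le\delta^{-1}e^{T+4}\}.$$
Note that $|Z_0^{\pm1}|\le\delta^{-1}$.

Suppose $H_l\in\mathcal H$. If $\varepsilon_0$ is small, then $0<H_{l+1}<I$. Since $H_l^{-1}A_l^{1/2}=Z_l^{1/2}$, Taylor expansion of the inverse gives
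$$Z_{l+1}=Z_l^{1/2}F_lZ_l^{1/2},\qquad F_l=I-t_l(I-\Omega_l)+O(e_l),\qquad e_l=t_l^2+|\mathcal E_l|,$$
with constants depending only on $\mathcal H$.

We have $|I-\Omega_l|\le1$, and any $k$ eigenvalues of $I-\Omega_l$ have sum at least $b$. Therefore
$$|F_l^{\pm1}|\le e^{t_l+Ce_l},\qquad|\wedge^kF_l|\le e^{-bt_l+Ce_l}.$$
Since $\pi_k(H)=|\wedge^kZ|$, submultiplicativity of the norm gives
$$|Z_{l+1}^{\pm1}|\le e^{t_l+Ce_l}|Z_l^{\pm1}|,\qquad\pi_k(H_{l+1})\le e^{-bt_l+Ce_l}\pi_k(H_l).$$
Choose $\varepsilon_0$ so that $C\sum e_l\le C(T+4)\varepsilon_0\le1$. By induction every $H_l$ lies in $\mathcal H$, and $\pi_k(H_N)\le3e^{-b\sum t_l}\pi_k(H_0)$. Both conclusions follow. ∎

## 4. The adaptive weight

A *flow of mass $M>0$* on $J\times\mathbb R^n$ is a pair $0\le\rho\in C(J;W^{1,1})$, $j\in C(J;L^1)$ with $\partial_t\rho+\operatorname{div}j=0$ and $\int\rho=M$. We usually suppress $t$. For a matrix field, $|\nabla H|=\sup_{|e|=1}|\partial_eH|$.

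**Proposition 6.** *Let $0<\gamma<k$ and $0<\delta<\frac14$. There are $\kappa\in(0,\frac14]$, $K\ge1$ and $\eta_0\in(0,1]$, depending only on $n,k,\gamma,\delta$, and for each $\eta\in(0,\eta_0]$ a number $\Lambda=\Lambda(n,k,\gamma,\delta,\eta)$, with the following property.*

*Let $(\rho,j)$ be a flow of mass $M$. Let $R>0$, $N\ge1$ and $r_l=\kappa^lR$. Let $H_0$ be a regular matrix field and $v\ge j^*$ a measurable function, possibly infinite, such that*
$$\delta I\le H_0\le(1-\delta)I,\qquad|\nabla H_0|\le\frac\eta R,\qquad|\partial_tH_0(w)|\le\frac{v(z)}R\ \text{ for }|w-z|\le R .$$
*Then there is a real regular function $a$ such that, with $H=H_0+D^2a$, the following hold at every time.*

1. *$0<H<I$ and $\pi_k(H)\le3\pi_k(H_0)$.*
2. *$\pi_k(H(z))\le\delta$ if $\mu(z,r)\ge\Lambda M(r/R)^\gamma$ for some $r\in[r_N,R]$.*
3. *$\int\partial_t\nabla a\cdot j\le\delta\int v|j|$.*
4. *$|\nabla H|\le K\eta\min\{r_N^{-1},\,R^{-1}+(\nabla\rho)^*\}$, and $|\partial_tH(w)|\le2v(z)/r_N$ for $|w-z|\le r_N$.*
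5. *$|\nabla a|\le K\eta R$ and $|D^2a(z)|\le K\eta M^{-1}\sum_{l<N}\kappa^{-l\gamma}\mu(z,r_l)$.*

It is essential that no constant depends on $N$.

*Proof.* Constants $c,C$, and those implicit in $\asymp$, depend only on $n,k,\gamma,\delta$. Constants $K$ may also depend on $\kappa$. We first take $\kappa$ small, and then $\eta_0$ small in terms of $\kappa$.

**Step 1: construction.** Put
$$b=\frac{k-\gamma}3,\qquad\sigma=\gamma+b,\qquad\beta=2-\sigma\in(0,2).$$
Then $\sigma+b=k-b$. Take $T,\varepsilon_0,\mathcal H$ from Lemma 5, and fix:

* a smooth matrix map $\mathbf A$, constant outside a compact set, with $cI\le\mathbf A\le I$ and $\mathbf A(H)=H(I-H)$ on $\mathcal H$;
* a smooth $\zeta:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,T]$ and to $0$ on $[T+1,\infty)$;
* a function $\chi\in C_c^\infty(B(0,\frac14);[0,1])$ equal to $1$ on $B(0,\frac18)$.

*Kernels.* For $cI\le A\le I$ and $\xi\in\mathbb R^n$, let
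$$p=\kappa^2+\xi\cdot A\xi,\qquad\Gamma_A(\xi)=\exp\Big(-\frac b\beta p^{\beta/2}\Big),\qquad W_A(\xi)=b\,p^{-\sigma/2}\,\Gamma_A(\xi).$$
The function $p\mapsto\exp(-\frac b\beta p^{\beta/2})$ is completely monotone. By Bernstein's theorem, the Schwartz function $\Gamma_A$ is a positive mixture of Gaussians. Hence $\widehat{\Gamma_A}\ge0$.

Direct differentiation gives $\nabla\Gamma_A=-W_AA\xi$ and
$$-D^2\Gamma_A=W_A\,A^{1/2}(I-\Omega_A)A^{1/2},\qquad\Omega_A=(\sigma+bp^{\beta/2})\,\frac{A^{1/2}\xi\otimes A^{1/2}\xi}{p}.\tag{4.1}$$
Let $W(\xi)=(\kappa+|\xi|)^{-\sigma}$. For $|\xi|\le\frac12$ we have $p\le1$ and $|\xi|^2\le Cp$. Therefore, for such $\xi$,
$$\Omega_A\ge0,\qquad\operatorname{tr}\Omega_A\le k-b,\qquad W_A\asymp W,\tag{4.2}$$
$$|\Gamma_A|+|\nabla\Gamma_A|+|\partial_A\Gamma_A|+|\partial_A\nabla\Gamma_A|\le C(1+|\xi|W).\tag{4.3}$$

*Local masses.* Let $\varphi(\xi)=\exp(-\sqrt{1+|\xi|^2})$ and
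$$m_l(z)=\int\varphi\Big(\frac{z-z'}{r_l}\Big)\rho(z')\,dz',\qquad D_0=M,\qquad D_{l+1}=\kappa^\gamma D_l+m_{l+1},\qquad\theta_l=\frac{m_l}{D_l}.$$
Then $0<\theta_l\le1$, $m_{l+1}\le m_l$, $D_l\ge\kappa^{l\gamma}M$ and $\mu(z,r_l)\le Cm_l(z)$. For $|w-z|\le r_l$ we have $m_l(w)\asymp m_l(z)$ and $D_l(w)\asymp D_l(z)$.

*Recursion.* Define positive measures in the variables $(w,z')$ by
$$d\nu_l^z=\frac{\eta}{D_l(w)}\,\chi\Big(\frac{z-w}{r_l}\Big)\chi\Big(\frac{z'-w}{r_l}\Big)\rho(z')\,dz'\,\frac{dw}{r_l^n}.$$
Write $\xi=(z-z')/r_l$, so that $|\xi|\le\frac12$ on the support. Start from $H_0$ and $\tau_0=0$. Given $H_l$ and $\tau_l$, set $A_l=\mathbf A(H_l)$ and
$$a_l(z)=-r_l^2\int\zeta(\tau_l(w))\,\Gamma_{A_l(w)}(\xi)\,d\nu_l^z,\qquad h_l(z)=\int W_{A_l(w)}(\xi)\,d\nu^z_l,$$
$$H_{l+1}=H_l+D^2a_l,\qquad\tau_{l+1}=\tau_l+h_l .$$
Finally let $a=\sum_{l<N}a_l$, so that $H=H_N$. The function $\tau_l$ serves as the elapsed time in Lemma 5, and $\zeta$ stops the recursion once that time exceeds $T+1$.

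All these functions are regular, by induction and the continuity equation. Moreover,
$$r_l^{-1}|\nabla a_l|+|D^2a_l|+h_l\le K\eta\,\frac{\mu(z,r_l)}{D_l(z)}\le K\eta .\tag{4.4}$$
This proves property 5.

**Step 2: the coefficients vary slowly.** Fix $(t,z)$. We treat two cases together:

* $\partial=\partial_t$ and $\lambda_l=v(z)/r_l$, where we may assume $v(z)<\infty$;
* $\partial$ is a unit spatial derivative and $\lambda_l=\min\{r_l^{-1},q\}$, where $q=R^{-1}+(\nabla\rho)^*(z)$.

In both cases $\lambda_l$ is nondecreasing in $l$. We claim that
$$\sum_{i\le l}\theta_i(z)\lambda_i\le K\lambda_l.\tag{4.5}$$
In the first case this follows by summing a geometric series. In the second case, the indices with $qr_i>\frac12$ satisfy $\lambda_i\le r_i^{-1}\le2\lambda_i$, so they contribute at most $4\lambda_l$.

If other indices occur, then $q<\infty$. Let $i_0$ be the first of them. The function $f(r)=r^{-n}\mu(z,r)$ satisfies
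$$|f'(r)|=\Big|\int_{B(0,1)}\xi\cdot\nabla\rho(z+r\xi)\,d\xi\Big|\le qf(r).$$
Since $f\not\equiv0$, there is $f_0>0$ with $e^{-qr}f_0\le f(r)\le e^{qr}f_0$ for all $r$. Regarding $\varphi$ as a function of the radius, we obtain for $qr_i\le\frac12$
$$m_i(z)=\int_0^\infty(-\varphi'(\varrho))\,\mu(z,\varrho r_i)\,d\varrho\asymp f_0r_i^n .$$
As $D_i\ge\kappa^{(i-i_0)\gamma}m_{i_0}$, it follows that $\theta_i\le C\kappa^{(i-i_0)(n-\gamma)}$ for $i\ge i_0$. This is summable because $\gamma<n$, and (4.5) follows.

Next, $\varphi$ is a positive superposition of indicators of centred balls. Hence $\int\varphi((z'-z)/r_l)|f(z')|\,dz'\le f^*(z)m_l(z)$ for every $f\in L^1$. Consequently,
$$\Big|\int\psi\Big(\frac{z'-z}{r_l}\Big)\partial\rho(z')\,dz'\Big|\le\lambda_lm_l(z)\qquad\text{if }|\psi|+|\nabla\psi|\le\varphi .\tag{4.6}$$
In the first case this uses $\partial_t\rho=-\operatorname{div}j$. In the second, the bound by $q\,m_l$ is direct, and the bound by $m_l/r_l$ follows by integration by parts. Applying (4.6) to $m_i(w)$ for $i\le l$ gives
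$$|\partial D_l(w)|\le C\lambda_lD_l(z)\qquad(|w-z|\le r_l).\tag{4.7}$$

Let $X_l=\sup_{|w-z|\le r_l}\big(|\partial H_l(w)|+|\partial\tau_l(w)|\big)$. Both $D^2a_l(\tilde z)$ and $h_l(\tilde z)$ have the form
$$\eta\int\bigg[\frac1{D_l(w)}\int\Psi\Big(H_l(w),\tau_l(w),\xi_1,\frac{z''}{r_l}\Big)\rho(w+z'')\,dz''\bigg]_{w=\tilde z-r_l\xi_1}d\xi_1 .$$
Here $\|\Psi\|_{C^1}\le K$, and $\Psi$ vanishes unless its last two arguments lie in $B(0,\frac14)$.

If $|\tilde z-z|\le r_{l+1}$, then $w$ and $w+z''$ lie in $B(z,r_l)$. The derivative $\partial$ falls on $D_l$, $H_l$, $\tau_l$ or $\rho$. Thus (4.6) and (4.7) give
$$X_{l+1}\le X_l+K\eta\,\theta_l(z)(\lambda_l+X_l).$$
By hypothesis $X_0\le\lambda_0$. For small $\eta_0$, induction and (4.5) yield
$$X_l\le X_0+K\eta\lambda_l\le2\lambda_l .$$
In the spatial case $X_0\le\eta\lambda_0$, so in fact $X_l\le K\eta\lambda_l$.

Taking $l=N$ proves property 4. We have also shown that, for $|w-z|\le r_l$,
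$$|H_l(w)-H_l(z)|+|\tau_l(w)-\tau_l(z)|\le K\eta\le\tfrac12,\tag{4.8}$$
$$|\partial_tH_l(w)|+|\partial_t\tau_l(w)|+|\partial_t\log D_l(w)|\le C\,v(z)/r_l .\tag{4.9}$$
The constant in (4.9) does not depend on $\kappa$.

**Step 3: the localization errors have small sum.** All quantities are now evaluated at a fixed $(t,z)$. Restricting the integral defining $h_l$ to $|w-z|\le r_l/16$ gives
$$h_l\ge\frac{c\eta}{D_l}\int_{|\xi|\le1/16}W(\xi)\rho(z')\,dz'.\tag{4.10}$$
The exponential decay of $\varphi$ gives
$$\varphi(\xi/\kappa)\le C\kappa^\sigma\big(W(\xi)\mathbf 1_{|\xi|\le1/16}+\varphi(\xi)\big).$$
Since $D_{l+1}\ge\kappa^\gamma D_l$ and $\sigma-\gamma=b$, we deduce that $\eta\theta_{l+1}\le C\kappa^b(h_l+\eta\theta_l)$. For small $\kappa$ we can sum in $l$ and absorb the last term:
$$\eta\sum_{l\le L}\theta_l\le2\eta+C\kappa^b\tau_L\qquad(0\le L\le N).\tag{4.11}$$

Call an index $l<N$ *active* at $(t,z)$ if $\tau_l\le T+2$. The active indices form an initial segment. By (4.4),
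$$\sum_{\rm active}h_l\le T+3.$$
If $l$ is not active, (4.8) shows that $\zeta(\tau_l)$ and its time derivative vanish on $B(z,r_l)$.

Define
$$g_l=\frac\eta{D_l}\int_{|\xi|\le1/2}\big(1+|\xi|W(\xi)\big)\rho(z')\,dz'.$$
Let $\varepsilon=\kappa^{b/3}$, which we may assume is at most $\frac1{16}$. Splitting at $|\xi|=\varepsilon$ and using (4.10) gives $g_l\le C\varepsilon h_l+C\varepsilon^{-2}\eta\theta_l$. With $\eta_0\le\kappa^b$, (4.11) then yields
$$\sum_{\rm active}g_l\le C\kappa^{b/3}.\tag{4.12}$$

**Step 4: properties 1 and 2.** Differentiate $a_l$ twice in $z$. By (4.3), the terms in which a derivative falls on $\chi((z-w)/r_l)$ are bounded by $Cg_l$. In the remaining term use (4.1). Then replace $\zeta(\tau_l(w))$ and the two outer factors $A_l(w)^{1/2}$ by their values at $z$. By (4.8), this costs at most $K\eta h_l$. We obtain, at the point $z$,
$$H_{l+1}=H_l+t_lA_l^{1/2}(I-\Omega_l)A_l^{1/2}+\mathcal E_l,$$
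where
$$t_l=\zeta(\tau_l)h_l,\qquad\Omega_l=\frac1{h_l}\int W_{A_l(w)}\,\Omega_{A_l(w)}\,d\nu_l^z\qquad(\Omega_l=0\text{ if }h_l=0).$$
For active $l$ we have $|\mathcal E_l|\le Cg_l+K\eta h_l$. For the other $l$, both $t_l$ and $\mathcal E_l$ vanish.

By (4.2), $\Omega_l\ge0$ and $\operatorname{tr}\Omega_l\le k-b$. Also
$$t_l\le K\eta,\qquad\sum t_l\le T+3,\qquad\sum|\mathcal E_l|\le C\kappa^{b/3}+K\eta .$$
So Lemma 5 applies once $\kappa$, and then $\eta_0$, are small. This proves property 1.

For property 2, choose $L\le N$ with $r_{L+1}<r\le r_L$. Then $D_L\ge m_L\ge c\Lambda M\kappa^{(L+1)\gamma}$. Since $m_l\le m_{l-1}\le D_{l-1}$, we have $D_l\le2D_{l-1}$, and therefore
$$\frac{D_l}{\kappa^\gamma D_{l-1}}=1+\frac{m_l}{\kappa^\gamma D_{l-1}}\le1+2\kappa^{-\gamma}\theta_l .$$
Taking logarithms, summing and using (4.11),
$$\log(c\kappa^\gamma\Lambda)\le\log\frac{D_L}{\kappa^{L\gamma}M}\le K\Big(1+\frac{\tau_N}\eta\Big).$$
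Choose $\Lambda$ so large that this forces $\tau_N\ge T$. Since $t_l=h_l$ while $\tau_l\le T$, we get $\sum t_l\ge T$. Lemma 5 now gives property 2.

**Step 5: property 3.** Write $a_l(z)=-\int\mathcal G_l(t,z,z')\rho(z')\,dz'$, where
$$\mathcal G_l=\eta r_l^2\int\frac{\zeta(\tau_l(w))}{D_l(w)}\,\chi_w(z)\chi_w(z')\,\Gamma_{A_l(w)}\Big(\frac{z-z'}{r_l}\Big)\frac{dw}{r_l^n},\qquad\chi_w=\chi\Big(\frac{\cdot-w}{r_l}\Big).$$
Put $\mathcal R_l(z)=-\int\nabla_z\partial_t\mathcal G_l\,\rho(z')\,dz'$. The continuity equation gives
$$\int\partial_t\nabla a_l\cdot j=\int\mathcal R_l\cdot j-\sum_{i,i'}\iint\partial_{z_i}\partial_{z'_{i'}}\mathcal G_l\;j_i(z)\,j_{i'}(z')\,dz\,dz' .$$
The double sum is nonnegative. Indeed, $\widehat{\Gamma_A}\ge0$, so Fourier inversion writes it as the integral of
$$\Big|\int j\cdot\nabla\big(\chi_w(z)e^{i\vartheta\cdot z/r_l}\big)\,dz\Big|^2$$
against a positive measure in $(w,\vartheta)$.

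By (4.3) and (4.9), $|\mathcal R_l(z)|\le Cv(z)g_l(z)$ if $l$ is active at $z$. Otherwise $\mathcal R_l(z)=0$. Summing with (4.12),
$$\int\partial_t\nabla a\cdot j\le C\kappa^{b/3}\int v|j| .$$
For small $\kappa$ this is property 3. ∎

## 5. The virial inequality

We return to $n=d+1$. Put $c_0=\frac{d\alpha}4-1>0$ and
$$\widetilde Q=\|\nabla u\|_2^2-\frac{d\alpha}{2(\alpha+2)}P .$$
Unlike $Q$, this functional contains the full gradient and the coefficient $d=n-1$ in both cases. It satisfies
$$\widetilde Q=\frac{d\alpha}2E-c_0\|\nabla u\|_2^2-\frac{d\alpha}4\int V|u|^2\le\frac{d\alpha}2E+c_0M-c_0G.\tag{5.1}$$

**Proposition 7.** *Let $M,G_0,\varepsilon>0$. There is $C_*=C_*(d,\alpha,M,G_0,\varepsilon)$ with the following property. For every solution of mass $M$ and every compact interval $J$ in its lifespan, there is $Y\in C^1(J)$ such that $|Y|\le C_*G^{1/2}$ and*
$$Y'\le4\widetilde Q+\varepsilon(G+P)\quad\text{on }J,\tag{5.2}$$
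$$Y'\le4Q+\varepsilon(G+P)\quad\text{whenever }G\le G_0.\tag{5.3}$$

*Proof.* Here $C$ depends only on $d$ and $\alpha$. Fix $s<\gamma<\gamma'<2$. Hölder's and Sobolev's inequalities give
$$\mu(z,r)\le C_Sr^{\gamma'}G .\tag{5.4}$$
Let $\delta\in(0,\frac14)$, to be chosen at the end.

**Parameters.** We apply Proposition 6 twice with this $\delta$.

* The first application is in dimension $d_x$, with $k=1$ and exponent $\frac12$. Its constants are $\kappa_1,K_1$. Fix an admissible $\eta=\eta_1$ and the corresponding $\Lambda_1$.
* The second is in dimension $n$, with $k=2$ and exponent $\gamma$. Its constants are $\kappa_2,K_2$.

For the second application, choose an admissible $\eta=\eta_2$ with
$$K_2\eta_2\le\delta,\qquad K_2\eta_2\frac{G_0}M\sum_{l\ge0}\kappa_2^{l(\gamma'-\gamma)}\le\delta ,\tag{5.5}$$
and let $\Lambda_2$ correspond to it. Since $0<s<\gamma$, there is $\mu_0>0$ such that
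$$\min\{\mu_0,\ (\Lambda_2M+C_SG_0)r^\gamma\}\le\delta^{2/\alpha}r^s\quad\text{for all }r>0.\tag{5.6}$$
Choose $N_1\ge1$ with $\Lambda_1M\kappa_1^{N_1/2}\le\mu_0$. Choose $\ell\ge2$ with $K_1\eta_1/\ell\le\eta_2$, and put $R_1=\kappa_1^{-N_1}\ell$. None of these choices depends on $u$ or $J$.

**The large-scale weight.** In the confined case let $\rho_1=\int\rho\,dy$ and $j_1=\int j_x\,dy$, where $j_x$ is the $x$-component of $j$. In the free case let $(\rho_1,j_1)=(\rho,j)$. This is a flow of mass $M$ on $\mathbb R^{d_x}$. Let $j_1^*$ be the maximal function of $j_1$ relative to $\rho_1$.

Apply Proposition 6 with $R=R_1$, $N=N_1$, initial matrix $\delta I$ and $v=j_1^*$. The smallest scale is $\ell$. We obtain $a^{(1)}(t,x)$ such that $H^{(1)}=\delta I+D_x^2a^{(1)}$ satisfies
$$0<H^{(1)}<I,\qquad|\nabla H^{(1)}|\le\eta_2,\qquad|\partial_tH^{(1)}(x')|\le j_1^*(x)\ \text{ for }|x'-x|\le1.\tag{5.7}$$
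Let $U_1=\{z:\mu(z,1)\ge\mu_0\}$. For $z\in U_1$, the ball $B(x,\ell)$ has $\rho_1$-mass at least $\mu_0$. Property 2 therefore gives
$$H^{(1)}\ge(1-\delta)I\quad\text{on }U_1.\tag{5.8}$$

**The small-scale weight.** Define the $n\times n$ matrix field
$$H_0=\big(\delta I+(1-2\delta)H^{(1)}\big)\oplus\sqrt\delta .$$
The last block acts in the $y$ direction and is absent in the free case.

By (5.7), Proposition 6 applies to $(\rho,j)$ with this $H_0$, with $R=1$, $v(z)=j^*(z)+j_1^*(x)$, and any $N=N_2$. It gives $a^{(2)}$ and $H=H_0+D^2a^{(2)}$. Set
$$a=a^{(1)}+a^{(2)},\qquad Y=\int\nabla a\cdot j,\qquad r_*=\kappa_2^{N_2}.$$
Property 5 gives $|\nabla a|\le K_1\eta_1R_1+\delta$. Hence $|Y|\le C_*G^{1/2}$, with $C_*$ independent of $N_2$.

**The last three terms of (2.1).** We have
$$D^2a-H=2\delta(H^{(1)}-I)\oplus(-\sqrt\delta).\tag{5.9}$$
Together with property 4, (5.5) and (5.7), this gives $|\nabla\Delta a|\le C\delta(1+(\nabla\rho)^*)$.

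Apply (2.2) to $\rho$ and to $\rho_1$. By Cauchy–Schwarz in $y$, we have $\int|j_1|^2/\rho_1\le4\|\nabla_xu\|_2^2$. Therefore
$$\int\big(v^2+((\nabla\rho)^*)^2\big)\rho\le CG .$$
In the confined case, $|\nabla a\cdot\nabla V|=2|y\,\partial_ya^{(2)}|\le2\delta|y|$. By property 3 and Cauchy–Schwarz, the sum of the last three terms of (2.1) is at most $C\delta G$.

**The Hessian.** Let
$$U_2=\{z:\mu(z,r)\ge\Lambda_2Mr^\gamma\text{ for some }r\in[r_*,1]\}.$$
On $U_2$, property 2 gives $\pi_2(H)\le\delta$.

On $U_1$, (5.8) shows that the eigenvalues of $H_0^{-1}-I$ in the $x$ block are at most $4\delta$. The remaining eigenvalue, if there is one, is at most $\delta^{-1/2}$. So property 1 gives $\pi_2(H)\le12\sqrt\delta$ on $U_1$.

Thus on $U_1\cup U_2$, at least $n-1=d$ eigenvalues of $H$ exceed $1-C\delta^{1/4}$. Since $0<H<I$ everywhere, (5.9) yields
$$D^2a\le(1+\sqrt\delta)I,\qquad\Delta a\ge d\,\mathbf 1_{U_1\cup U_2}-C\delta^{1/4}.\tag{5.10}$$

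If $G\le G_0$, then property 5, (5.4) and (5.5) give $|D^2a^{(2)}|\le C\delta$. Let $\Pi_x$ be the projection onto the $x$ directions. At such times, (5.7) and (5.8) give
$$D^2a\le\Pi_x+C\delta I,\qquad\Delta a\ge d_x\mathbf 1_{U_1}-C\delta .\tag{5.11}$$

**Conclusion.** Let $\mathcal U$ be the complement of $U_1\cup U_2$ when $G>G_0$, and the complement of $U_1$ when $G\le G_0$. In both cases, (5.4) and (5.6) give
$$\mu(z,r)\le\delta^{2/\alpha}r^s\qquad(z\in\mathcal U,\ r_*\le r\le1).$$
The solution is bounded in $H^1$ on $J$. We can therefore choose $N_2$ so large that the last term in Lemma 4 is at most $\delta M$ throughout $J$. This is the only parameter that depends on $u$ and $J$. Lemma 4 then gives
$$\int_{\mathcal U}|u|^{\alpha+2}\le C\delta G .$$

Inserting (5.10) into (2.1) now gives $Y'\le4\widetilde Q+C\delta^{1/4}(G+P)$ on $J$. When $G\le G_0$, inserting (5.11) gives $Y'\le4Q+C\delta(G+P)$. Choose $\delta$ with $C\delta^{1/4}\le\varepsilon$. ∎

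## 6. Proofs of the theorems

### Proof of Theorem 3

We have $P=(\alpha+2)(\frac{G-M}2-E)$ and $G\ge M$. Hence $G+P\le C_1G$ for some $C_1=C_1(\alpha,M,E)$.

**(a)** We may assume that $J$ is compact. By (5.1), there is $G_0=G_0(d,\alpha,M,E)>0$ such that $4\widetilde Q\le-2c_0G$ whenever $G>G_0$. When $G\le G_0$, the hypothesis gives $4Q\le-4q_0G/G_0$.

Put $c=\min\{c_0,2q_0/G_0\}$ and apply Proposition 7 with $\varepsilon=c/C_1$. On all of $J$,
$$Y'\le-cG\le-\frac c2\Big(M+\frac{Y^2}{C_*^2}\Big).$$
Therefore
$$\frac d{dt}\arctan\frac{Y}{C_*\sqrt M}\le-\frac{c\sqrt M}{2C_*},$$
and so $|J|\le2\pi C_*/(c\sqrt M)$.

**(b)** Apply Proposition 7 on $J=[t_0-2h,t_0+2h]$ with $G_0=1$ and $\varepsilon=c_0/C_1$. By (5.1) and (5.2), $3c_0G\le C-Y'$.

Take $\psi\in C_c^1(\operatorname{int}J)$ with $0\le\psi\le1$, $|\psi'|\le2/h$, and $\psi=1$ on $[t_0-h,t_0+h]$. Then
$$3c_0\int\psi^2G\le C\int\psi^2+2C_*\int|\psi\psi'|\,G^{1/2}\le C\int(\psi^2+\psi'^2)+c_0\int\psi^2G .$$
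Absorbing the last term proves (b). ∎

### Proof of Theorem 1

It suffices to show that $Q$ is uniformly negative along the flow. This variational step is of a standard type (compare [AC, LMSZ]). We include it in order to cover all $d\ge1$ and $\omega>-1$.

Since $-\partial_y^2+y^2\ge1$, the form
$$L_\omega(\phi)=\|\nabla\phi\|_2^2+\|y\phi\|_2^2+\omega\|\phi\|_2^2$$
is equivalent to $\|\phi\|_\Sigma^2$. So $c_*=\inf\{L_\omega(\phi):P(\phi)=1\}$ is positive.

This infimum is attained. By Lions' vanishing lemma, the members of a minimizing sequence carry a fixed amount of mass on some unit balls. The $y$-coordinates of these balls are bounded, because $\|y\phi\|_2$ is bounded. After translation in $x$, a subsequence therefore has a nonzero weak limit $\phi$. The Brezis–Lieb lemma gives
$$1\ge P(\phi)^{2/(\alpha+2)}+(1-P(\phi))^{2/(\alpha+2)}.$$
This forces $P(\phi)=1$, so $\phi$ is a minimizer.

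A multiple of this minimizer solves (1.3) and has action $\frac{\alpha}{2(\alpha+2)}c_*^{(\alpha+2)/\alpha}$. Every nonzero function with $L_\omega=P$ has at least this action. Hence
$$S_\omega(\phi)\ge m_{GS}\qquad\text{whenever }\phi\ne0\text{ and }L_\omega(\phi)=P(\phi).\tag{6.1}$$

Now let $\phi\ne0$ with $Q(\phi)\le0$, and put $\phi^\lambda(x,y)=\lambda^{d/2}\phi(\lambda x,y)$. Then $\lambda\partial_\lambda S_\omega(\phi^\lambda)=Q(\phi^\lambda)$. Since $d\alpha/2>2$, the function $S_\omega(\phi^\lambda)$ attains its maximum at the unique zero $\lambda_*$ of $Q(\phi^\lambda)$, and $\lambda_*\le1$.

The quantity $(L_\omega-P)(\phi^\lambda)$ is positive for small $\lambda$ and negative for large $\lambda$. So (6.1) gives $S_\omega(\phi^{\lambda_*})\ge m_{GS}$. Moreover,
$$\Big(S_\omega-\frac2{d\alpha}Q\Big)(\phi^\lambda)=\Big(\frac12-\frac2{d\alpha}\Big)\lambda^2\|\nabla_x\phi\|_2^2+\frac12\big(\|\partial_y\phi\|_2^2+\|y\phi\|_2^2+\omega\|\phi\|_2^2\big)$$
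is increasing in $\lambda$. Comparing $\lambda_*$ with $1$, we find
$$Q(\phi)\le-\frac{d\alpha}2\big(m_{GS}-S_\omega(\phi)\big).$$

Let $u_0\in\mathcal K^-_\omega$ and $q_0=\frac{d\alpha}2(m_{GS}-S_\omega(u_0))>0$. Since $S_\omega$ is conserved, the continuous function $Q(u(t))$ never takes a value in $(-q_0,0]$. It is negative at $t=0$, so $Q(u(t))\le-q_0$ on the whole lifespan. Theorem 3(a) completes the proof. ∎

### Proof of Theorem 2

Let $\vartheta=n\alpha/4>1$ and
$$X(t)=\frac{M^g\|\nabla u(t)\|_2^2}{M(\Phi)^g\|\nabla\Phi\|_2^2}.$$
In the free case, $Q=2\vartheta E-(\vartheta-1)\|\nabla u\|_2^2$. The Pohozaev identity states that $Q(\Phi)=0$. Hence, whenever $X(t)\ge1$,
$$Q(u(t))\le-q_0,\qquad q_0=2\vartheta M^{-g}\big(M(\Phi)^gE(\Phi)-M^gE\big)>0 .$$
Weinstein's sharp Gagliardo–Nirenberg inequality [W], for which $\Phi$ is an optimizer, can be written as
$$Q(u)\ge(1-X^{\vartheta-1})\|\nabla u\|_2^2 .$$
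These two inequalities show that $X(t)=1$ is impossible. Since $X(0)>1$, we have $X>1$ and $Q\le-q_0$ on the whole lifespan. Theorem 3(a) applies. ∎

## References

[AC] A. H. Ardila and R. Carles, *Global dynamics below the ground states for NLS under partial harmonic confinement*, Commun. Math. Sci. 19 (2021), 993–1032.

[AN] T. Akahori and H. Nawa, *Blowup and scattering problems for the nonlinear Schrödinger equations*, Kyoto J. Math. 53 (2013), 629–672.

[C] T. Cazenave, *Semilinear Schrödinger Equations*, Courant Lecture Notes 10, AMS, 2003.

[CKSTT] J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, *Global existence and scattering for rough solutions of a nonlinear Schrödinger equation on $\mathbb R^3$*, Comm. Pure Appl. Math. 57 (2004), 987–1014.

[DWZ] D. Du, Y. Wu and K. Zhang, *On blow-up criterion for the nonlinear Schrödinger equation*, Discrete Contin. Dyn. Syst. 36 (2016), 3639–3650.

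[G] R. T. Glassey, *On the blowing up of solutions to the Cauchy problem for nonlinear Schrödinger equations*, J. Math. Phys. 18 (1977), 1794–1797.

[H] L. I. Hedberg, *On certain convolution inequalities*, Proc. Amer. Math. Soc. 36 (1972), 505–510.

[HR] J. Holmer and S. Roudenko, *Divergence of infinite-variance nonradial solutions to the 3D NLS equation*, Comm. Partial Differential Equations 35 (2010), 878–905.

[LMSZ] T. Liu, Z. Ma, Y. Song and J. Zheng, *Dynamics of focusing nonlinear Schrödinger equation with partial harmonic confinement in higher dimensions*, arXiv:2603.26372.

[LY] B. Liu and B. Yang, *Finite-time blowup for focusing nonlinear Schrödinger equations with $0<s_c\le1/2$*, arXiv:2612.14554.

[Mar] Y. Martel, *Blow-up for the nonlinear Schrödinger equation in nonisotropic spaces*, Nonlinear Anal. 28 (1997), 1903–1908.

[Mat] P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge University Press, 1995.

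[OT] T. Ogawa and Y. Tsutsumi, *Blow-up of $H^1$ solution for the nonlinear Schrödinger equation*, J. Differential Equations 92 (1991), 317–330.

[W] M. I. Weinstein, *Nonlinear Schrödinger equations and sharp interpolation estimates*, Comm. Math. Phys. 87 (1983), 567–576.

[Y] B. Yang, *Finite-time blowup for the 3D focusing cubic nonlinear Schrödinger equation*, arXiv:2611.40675.
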